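\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\rmin}{\underline{r}}
\newcommand{\rmax}{\overline{r}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\udimb}{\overline{dim}_B}
\DeclareMathOperator{\Vis}{Vis}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

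\title{Visible parts of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the visibility conjecture for planar self-similar sets satisfying the open set condition: from almost every direction, the visible part of such a set $X$ has Hausdorff dimension $\min\{\dimh(X),1\}$. Nothing is assumed about the contraction ratios, the rotations, or the projections of $X$. The result persists under the asymptotically weak separation condition. It also holds in $\R^d$, with $d-1$ in place of $1$, when the orthogonal parts generate a virtually abelian group.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the Hausdorff dimension of the part of a planar self-similar set that can be seen from a typical direction. A point of a compact set $X\subset\R^d$ is visible from the direction $\theta$ if the open half-line leaving the point in that direction avoids $X$. The visible part and $X$ have the same projection along $\theta$. By the Marstrand--Mattila projection theorem, the dimension of the visible part is therefore at least $\min\{\dimh(X),d-1\}$ for almost every $\theta$. The visibility conjecture asserts that equality holds; see \cite{JJMO} and \cite[Problem~11]{Mattila2004}. The difficulty is the upper bound when $\dimh(X)>d-1$.

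For arbitrary compact sets, Orponen \cite{Orponen} obtained the first almost sure upper bound below $d$, and D\k{a}browski \cite{Dabrowski} improved it to $d-\frac16$. The conjecture itself appears to require some structure: a recent preprint of Orponen and Rutar \cite{OrponenRutar}, which we quote from memory and do not use, disproves it for general compact planar sets. It is known to hold for quasicircles \cite{JJMO} and for fractal percolation \cite{AJJRS}.

For self-similar and self-affine sets, all the earlier proofs we know of assume that the projections are topologically simple. Falconer and Fraser \cite{FalconerFraser} treated planar self-similar sets with the convex open set condition whose projections are intervals. Rossi \cite{Rossi} treated dominated self-affine sets satisfying a projection condition. J\"arvenp\"a\"a, J\"arvenp\"a\"a, Suomala, and Wu \cite{JJSW} treated planar self-similar sets with a finite rotation group, in directions where the projection is a countable union of intervals. Without such an assumption, the best estimate we are aware of is due to D\k{a}browski \cite{Dabrowski}. For an Ahlfors regular set of dimension $s>d-1$ it reads $s-a(s-d+1)$, where $a>0.183$ is an absolute constant. We obtain the conjectured value $d-1$ with no hypothesis on the projections.

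Our scheme has a parallel in the work of B\'ar\'any, K\"aenm\"aki, and Rossi \cite{BKR} on the Assouad dimension of self-affine sets. They magnify the set by inverse branches, follow a point together with a line under the resulting skew-product, and bound what is seen by the dimension of a projection plus the dimension of the largest slice. None of their theorems applies to similarities, but the principle does. Suppose that the line of sight through a visible point passes close to a substantial amount of mass lying in front of the point. The line must then slip through a hole. Such lines have dimension at most $2(d-1)-s$, and the largest slice has dimension at most $s-(d-1)$. The two numbers add up to exactly $d-1$. Controlling the holes by the Sobolev regularity of projections is an idea of Orponen \cite{Orponen}, also used in \cite{Dabrowski}.

It remains to show that lines of sight do pass close to such mass, except on ranges of scales where the points are cheap to cover anyway. In \cite{BKR}, recurrence of the skew-product is needed only at typical points. Visible points are far from typical and depend on the direction, so we need a statement about every orbit. We get one from an entropy decrement argument in the spirit of Tao \cite{Tao}: for almost every direction, every long word can be cut into blocks most of which behave as if they were independent of the direction. A related phenomenon, one full measure set of parameters serving all ergodic measures at once, was found by B\'ar\'any, Simon, and \'Spiewak \cite{BSS}.

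Notation and standard facts are gathered in Section~\ref{sec:preli}, and the results are stated in Section~\ref{sec:main}. Section~\ref{sec:slices} contains the entropy decrement argument and the bound for slices. Section~\ref{sec:visible} deals with visible parts.

\section{Preliminaries}\label{sec:preli}

Throughout, $d\ge2$ and $k=d-1$. The letter $C$ stands for a constant which may change from line to line. It may depend on the self-similar system and on exponents fixed beforehand, but never on a scale, a word, or a direction.

\subsection{Shift space}
Fix $m\ge2$. We write $\Sigma_n$, $\Sigma_*$, and $\Sigma$ for the sets of words over $\{1,\ldots,m\}$ of length $n$, of finite length, and of infinite length. The length of $\iii$ is $|\iii|$, its prefix of length $n$ is $\iii|_n$, and $\jjj\preceq\iii$ means that $\jjj$ is a prefix of $\iii$. The shift $\sigma$ deletes the first letter of a word. If $q$ is a non-negative function on a finite set of words, then
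\[
  q[\jjj]=\sum_{\iii\,:\,\jjj\preceq\iii}q(\iii),\qquad \jjj\in\Sigma_*.
\]
We denote by $\PP_n$ the set of probability vectors on $\Sigma_n$ with positive entries.

\subsection{Self-similar set}
Let $\fii_i(x)=r_iO_ix+v_i$, $i\in\{1,\ldots,m\}$, where $0<r_i<1$, $O_i\in O(d)$, and $v_i\in\R^d$. The \emph{self-similar set} is the non-empty compact set $X$ with $X=\bigcup_i\fii_i(X)$. We exclude singletons and normalize so that $\diam(X)=1$. Write $\rmin=\min_ir_i$, $\rmax=\max_ir_i$, and $s=\dimh(X)$. By \cite{Falconer}, the box dimension of $X$ exists and equals $s$.

For $\iii=i_1\cdots i_n$, the map $\fii_\iii=\fii_{i_1}\circ\cdots\circ\fii_{i_n}$ has ratio $r_\iii$ and orthogonal part $O_\iii$. We set $X_\iii=\fii_\iii(X)$. For $\iii\in\Sigma$, the only point of $\bigcap_nX_{\iii|_n}$ is denoted by $\pi\iii$. For $0<\rho<1$, let $\Lambda(\rho)$ be the set of finite words $\iii$ with $r_\iii\le\rho<r_{\iii|_{|\iii|-1}}$. Such words satisfy $r_\iii>\rmin\rho$.

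The set $X$ satisfies the \emph{asymptotically weak separation condition} (cf.\ \cite{Feng}) if for every $\eps>0$ there is $C$ such that
\begin{equation}\label{eq:awsc}
  \#\{\fii_\iii:\iii\in\Lambda(\rho)\text{ and }X_\iii\cap B(x,\rho)\ne\emptyset\}\le C\rho^{-\eps}
\end{equation}
for all $x\in\R^d$ and $0<\rho<1$. Under the open set condition the left-hand side is bounded \cite{Hutchinson}, and its boundedness is a standard formulation of the weak separation condition.

To dispose of exact overlaps, order $\Sigma_*$ first by length and then lexicographically. Call $\iii$ \emph{reduced} if it is the least word defining the map $\fii_\iii$. The order is preserved by concatenation on either side, so subwords of reduced words are reduced. Let $\Gamma_n$ and $\Gamma(\rho)$ be the sets of reduced words in $\Sigma_n$ and $\Lambda(\rho)$. Let $\Gamma$ be the set of infinite words all of whose prefixes are reduced. For $x\in X$, the reduced words $\iii$ with $x\in X_\iii$ form an infinite tree, so K\"onig's lemma gives $\pi\Gamma=X$. Under the open set condition every word is reduced.

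\begin{lemma}\label{lem:count}
Suppose that $X$ satisfies the asymptotically weak separation condition. For every $\eps>0$ there is $C$ such that
\[
  \#\{\iii\in\Gamma(\rho):X_\iii\cap B(x,R)\ne\emptyset\}\le C\rho^{-\eps}(R/\rho)^s
\]
for all $x\in\R^d$, $0<\rho<1$, and $R\ge\rho$. In particular, $\#\Gamma(\rho)\le C\rho^{-d-1}$.
\end{lemma}

\begin{proof}
Distinct reduced words define distinct maps. As $X$ has box dimension $s$, the bound \eqref{eq:awsc} gives $\#\Gamma(\rho)\le C\rho^{-s-2\eps/3}$. This settles the case $R\ge1$. If $R<1$, write $\iii=\jjj\kkk$ with $\jjj\in\Gamma(R)$. By \eqref{eq:awsc} there are at most $CR^{-\eps/3}$ choices for $\jjj$. The word $\kkk$ is empty or belongs to $\Gamma(\rho/r_\jjj)$, which leaves at most $C(R/\rho)^{s+2\eps/3}$ choices for it.
\end{proof}

\subsection{Directions and visible parts}
Let $\lambda$ be the rotation invariant probability measure on the unit sphere $S^k\subset\R^d$. For $\theta\in S^k$ and $\iii\in\Sigma_*$, put $\theta_\iii=O_\iii^{-1}\theta$. Then $\theta_{\iii\jjj}=(\theta_\iii)_\jjj$, and $\fii_\iii^{-1}$ takes lines parallel to $\theta$ to lines parallel to $\theta_\iii$. The map $(\iii,\theta)\mapsto(\sigma\iii,\theta_{\iii|_1})$ is the analogue of the skew-product in \cite{BKR}.

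The orthogonal parts have \emph{subexponential growth} if
\[
  g(n)=\#\{O_\iii:|\iii|\le n\}
\]
satisfies $\frac1n\log g(n)\to0$. This is the case when they generate a virtually abelian group, for instance a finite or a commutative one. In the plane it is automatic. Indeed, fix a reflection and write each $O_i$ as a rotation by an angle $\alpha_i$, possibly composed with that reflection. If $|\iii|\le n$, then $O_\iii$ has the same form with an angle $\sum_ia_i\alpha_i$, where the $a_i$ are integers with $|a_i|\le n$. Hence $g(n)\le2(2n+1)^m$.

The \emph{visible part} of $X$ from the direction $\theta$ is
\[
  \Vis_\theta(X)=\{x\in X:x+\tau\theta\notin X\text{ for all }\tau>0\}.
\]
Since $\fii_\jjj(x+\tau\theta_\jjj)=\fii_\jjj(x)+r_\jjj\tau\theta$, visibility survives magnification: for $\iii\in\Sigma$ and $n\in\N$,
\begin{equation}\label{eq:magnify}
  \pi\iii\in\Vis_\theta(X)\quad\Longrightarrow\quad\pi\sigma^n\iii\in\Vis_{\theta_{\iii|_n}}(X).
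\end{equation}

\subsection{Projections and energies}
Let $P_\theta$ be the orthogonal projection onto $\theta^\perp$. The \emph{tube} of radius $\rho$ through $x$ is $T(x,\theta,\rho)=\{z\in\R^d:|P_\theta(z-x)|\le\rho\}$. We have
\begin{equation}\label{eq:transversal}
  \|P_\theta-P_{\theta'}\|\le2|\theta-\theta'|\quad\text{and}\quad\lambda(\{\theta:|P_\theta z|\le\rho\})\le C(\rho/|z|)^k
\end{equation}
for $z\ne0$. The Marstrand--Mattila theorem states that $\dimh(P_\theta X)=\min\{s,k\}$ for $\lambda$-almost all $\theta$; see \cite[Chapter~9]{Mattila1995}.

Let $\nu$ be a finite measure with compact support and let $k\le t<d$. The Fourier transform of $P_\theta\nu$ is the restriction of $\widehat\nu$ to $\theta^\perp$. Define
\[
  I_t(\nu)=\iint|x-z|^{-t}\dd\nu(x)\dd\nu(z),\qquad E_t(\nu,\theta)=\int_{\theta^\perp}|\widehat\nu(\xi)|^2|\xi|^{t-k}\dd\xi.
\]
Recall that $I_t(\nu)$ is a constant multiple of $\int_{\R^d}|\widehat\nu(\xi)|^2|\xi|^{t-d}\dd\xi$; see \cite[Theorem~3.10]{Mattila2015}. Integration in polar coordinates therefore gives
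\begin{equation}\label{eq:energy}
  \int E_t(\nu,\theta)\dd\lambda(\theta)=c(d,t)I_t(\nu).
\end{equation}
If $E_t(\nu,\theta)<\infty$, then $P_\theta\nu$ has a density in $L^2(\theta^\perp)$. The square of its norm is $E_k(\nu,\theta)$.

\section{Main results}\label{sec:main}

The principal result confirms the visibility conjecture for separated self-similar sets in the plane, and for a natural class of them in higher dimensions.

\begin{theorem}\label{thm:visible}
Let $X\subset\R^d$ be a self-similar set satisfying the asymptotically weak separation condition, and suppose that its orthogonal parts have subexponential growth. Then
\[
  \dimh(\Vis_\theta(X))=\min\{\dimh(X),d-1\}
\]
for $\lambda$-almost all $\theta$. In particular, this holds for every planar self-similar set satisfying the open set condition.
\end{theorem}

The proof is given in Section~\ref{sec:visible}. As far as the almost sure Hausdorff dimension is concerned, the theorem removes the assumptions on projections from \cite{FalconerFraser,JJSW}, as well as the finiteness of the rotation group from \cite{JJSW}. For these sets it replaces the bound of \cite{Dabrowski} by the sharp one. It says nothing about individual directions, about arbitrary overlaps, or about rotation groups of exponential growth when $d\ge3$.

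One ingredient is a bound for the largest slice, which is proved in Section~\ref{sec:slices}. Marstrand's slicing theorem gives such a bound for almost every line in a typical direction, whereas we need it for all of them.

\begin{theorem}\label{thm:slices}
Let $X$ be as in Theorem~\ref{thm:visible} and suppose that $\dimh(X)>d-1$. Then, for $\lambda$-almost all $\theta$, every line $\ell$ parallel to $\theta$ satisfies
\[
  \udimb(X\cap\ell)\le\dimh(X)-(d-1).
\]
\end{theorem}

For several planar classes, much more precise information on the admissible directions is available; see Shmerkin \cite{Shmerkin}, Wu \cite{Wu}, and the recent work of Shmerkin and Usuki \cite{ShmerkinUsuki}. We include a proof because we need a version which is quantitative in the direction, and because it is short.

\begin{example}
Let $e_1,\ldots,e_4$ be the points $(\pm1,0)$ and $(0,\pm1)$, let $O_1,\ldots,O_4\in O(2)$ be arbitrary, and set
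\[
  \fii_i(x)=\tfrac{3}{10}O_ix+\tfrac{7}{10}e_i.
\]
The images of the closed unit disc are disjoint and contained in that disc. Thus the open set condition holds and $s=\log4/\log\frac{10}{3}\approx1.151$. The projection along $(1,1)$ has a gap, since the centres of the four discs project to two points at distance $7\sqrt2/10>6/10$. So \cite{FalconerFraser} does not apply, and \cite{JJSW} does not apply if some $O_i$ has infinite order. The estimate of \cite{Dabrowski} bounds the dimension of almost every visible part by about $1.12$. By Theorem~\ref{thm:visible}, the dimension is $1$.
\end{example}

\section{Slices}\label{sec:slices}

From now on, $X$ is as in Theorem~\ref{thm:visible}. Except in the first paragraph of the proof of that theorem, we also assume that $s>k$.

We begin with the substitute for recurrence. A \emph{test} assigns a set $\mathcal B(Q,\theta)\subset\Sigma_n$ to every $n\in\N$, $Q\in\PP_n$, and $\theta\in S^k$. For $a\in\{1,2\}$, let
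\[
  \mathcal B_a(Q,\theta)=\bigcup_{|\theta'-\theta|<a\rmin^n}\mathcal B(Q,\theta').
\]
For a fixed word $\iii$, the set of $\theta$ with $\iii\in\mathcal B_a(Q,\theta)$ is open. The test is \emph{rare} if there is $c>0$ such that
\begin{equation}\label{eq:rare}
  \int Q(\mathcal B_2(Q,\theta))\dd\lambda(\theta)\le e^{-cn}
\end{equation}
for all large $n$ and all $Q\in\PP_n$. If $\iii=\iii_1\cdots\iii_p$ with each $\iii_j\in\Sigma_n$, we call the $\iii_j$ the \emph{$n$-blocks} of $\iii$. The $j$th block \emph{fails} for $(Q,\theta)$ if $\iii_j\in\mathcal B(Q,\theta_{\iii_1\cdots\iii_{j-1}})$.

The point of the next proposition is that the vectors $Q_h$ do not depend on $\theta$, while the conclusion holds for every word. Many failures at one block length make a word more probable at the next length, and this cannot go on indefinitely.

\begin{proposition}\label{prop:decrement}
Fix a rare test and $\eps>0$. There are $M,H\in\N$ and $c'>0$ such that the following holds for all large $n$. Write $n_h=M^hn$ and $N=n_H$. There exist $Q_h\in\PP_{n_h}$ for $0\le h<H$, and a set $\Theta_n\subset S^k$ with $\lambda(\Theta_n)\le e^{-c'n}$, such that for every $\theta\notin\Theta_n$ and every $\iii\in\Sigma_N$ there is $h<H$ for which at most $\eps N/n_h$ of the $n_h$-blocks of $\iii$ fail for $(Q_h,\theta)$.
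\end{proposition}

\begin{proof}
Let $c$ be as in \eqref{eq:rare}. There is $A>0$, depending only on $d$ and $\rmin$, such that for each $l\in\N$ there is a set $\Omega_l\subset S^k$ with $\#\Omega_l\le e^{Al}$ from which every direction is at distance less than $\rmin^l$. Choose integers $M\ge8A/(c\eps)$ and $H>4\log m/(c\eps)$.

Let $Q_0$ be uniform on $\Sigma_n$. Suppose that $Q_h$ has been defined. For $\omega\in S^k$, put
\[
  Q_h^\omega=\tfrac12Q_h+\tfrac12Q_h(\,\cdot\mid\mathcal B_1(Q_h,\omega)),
\]
with $Q_h^\omega=Q_h$ if $\mathcal B_1(Q_h,\omega)$ is empty. Define $Q_{h+1}\in\PP_{n_{h+1}}$ by
\[
  Q_{h+1}(\jjj_1\cdots\jjj_M)=\frac{1}{\#\Omega_{n_h}}\sum_{\omega\in\Omega_{n_h}}\prod_{j=1}^MQ_h^{\omega_{\jjj_1\cdots\jjj_{j-1}}}(\jjj_j),\qquad\jjj_j\in\Sigma_{n_h}.
\]
This defines $Q_0,\ldots,Q_H$. Let $\Theta_n$ be the set of $\theta$ for which
\[
  Q_h(\mathcal B_2(Q_h,\theta_\kkk))>e^{-cn_h/2}
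\]
for some $h<H$ and some word $\kkk$ with $|\kkk|\le N$. By \eqref{eq:rare}, Markov's inequality, and the rotation invariance of $\lambda$, we have $\lambda(\Theta_n)\le Hg(N)e^{-cn/2}$. This is at most $e^{-cn/4}$ for large $n$.

Fix $\theta\notin\Theta_n$ and $\iii\in\Sigma_N$. Let $L_h$ be the sum of $-\log Q_h(\jjj)$ over the $n_h$-blocks $\jjj$ of $\iii$, and let $b_h$ be the number of these blocks which fail for $(Q_h,\theta)$. Then $L_0=N\log m$ and $L_H\ge0$.

Consider an $n_{h+1}$-block $\jjj_1\cdots\jjj_M$ of $\iii$, preceded by the prefix $\kkk$. Choose $\omega\in\Omega_{n_h}$ with $|\omega-\theta_\kkk|<\rmin^{n_h}$. The directions $\omega^j=\omega_{\jjj_1\cdots\jjj_{j-1}}$ and $\theta^j=\theta_{\kkk\jjj_1\cdots\jjj_{j-1}}$ are equally close to each other, so
\[
  \mathcal B(Q_h,\theta^j)\subset\mathcal B_1(Q_h,\omega^j)\subset\mathcal B_2(Q_h,\theta^j).
\]
We always have $Q_h^{\omega^j}(\jjj_j)\ge\frac12Q_h(\jjj_j)$. If $\jjj_j$ fails, the inclusions improve this to $Q_h^{\omega^j}(\jjj_j)\ge\frac12e^{cn_h/2}Q_h(\jjj_j)$. Keeping only the term $\omega$ in the definition of $Q_{h+1}$ and summing over the blocks, we obtain
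\[
  L_{h+1}\le L_h+\frac{N}{n_{h+1}}An_h+\frac{N}{n_h}\log2-\frac{c}{2}b_hn_h.
\]
Suppose that $b_h>\eps N/n_h$ for every $h<H$. If $n\ge8\log2/(c\eps)$, then $L_{h+1}\le L_h-c\eps N/4$ for every $h<H$. By the choice of $H$ this forces $L_H<0$, which is impossible.
\end{proof}

Our first application uses a test which does not involve $Q$. A fixed cylinder seldom lies in an overfull tube, and the proposition turns this into a bound for all tubes.

\begin{proposition}\label{prop:tubes}
For every $\eps>0$ there is $c>0$ such that, for all sufficiently small $\rho_0>0$, the following holds for all $\theta$ outside a set of measure at most $\rho_0^c$. If $0<\rho\le\rho_0$ and $x\in\R^d$, then
\begin{equation}\label{eq:tubes}
  \#\{\iii\in\Gamma(\rho):X_\iii\cap T(x,\theta,\rho)\ne\emptyset\}\le\rho^{-(s-k+\eps)}.
\end{equation}
\end{proposition}

\begin{proof}
Write $u=s-k+\eps/4$. Say that a word $\iii$ is \emph{close} to a line $\ell$ if $\dist(X_\iii,\ell)\le r_\iii$. Let $\mathcal B(Q,\theta)$ consist of those $\iii\in\Gamma_n$ for which some line parallel to $\theta$ is close to $\iii$ and to more than $r_\iii^{-u}$ words $\jjj\in\Gamma_n$ with $r_\jjj=r_\iii$.

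We check that this test is rare. Fix $\iii\in\Gamma_n$, put $\rho=r_\iii$, and choose a point $x_\jjj\in X_\jjj$ for each $\jjj\in\Gamma(\rho)$. Every reduced word of ratio $\rho$ belongs to $\Gamma(\rho)$. If $\iii\in\mathcal B_2(Q,\theta)$, then the first bound in \eqref{eq:transversal} and $\rmin^n\le\rho$ show that
\[
  Z(\theta)=\#\{\jjj\in\Gamma(\rho):|P_\theta(x_\jjj-x_\iii)|\le8\rho\}>\rho^{-u}.
\]
Group the words $\jjj$ according to the dyadic size of $|x_\jjj-x_\iii|/\rho$. By Lemma~\ref{lem:count}, the second bound in \eqref{eq:transversal}, and $s>k$,
\[
  \int Z\dd\lambda\le C\rho^{-\eps/8}\sum_{j\ge0\,:\,2^j\rho\le2}2^{j(s-k)}\le C\rho^{-(s-k)-\eps/8}.
\]
Hence $\lambda(\{\theta:\iii\in\mathcal B_2(Q,\theta)\})\le C\rmax^{\eps n/8}$ for every $\iii$, and \eqref{eq:rare} follows.

Choose $\eps'>0$ with $m^{\eps'}\rmax^{\eps/4}<1$ and apply Proposition~\ref{prop:decrement} with $\eps'$. Given a large $L\in\N$, let $n=\lfloor L/M^H\rfloor$, so that $0\le L-N<M^H$. Fix $\theta\notin\Theta_n$ and a line $\ell$ parallel to $\theta$. We claim that
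\begin{equation}\label{eq:wordlength}
  \sum_{\iii\in\Gamma_L\text{ close to }\ell}r_\iii^{u+\eps/4}\le1.
\end{equation}
Sort the words $\iii$ according to the index $h$ that the proposition provides for $\iii|_N$ and the positions of the failing blocks. There are at most $H2^{M^H}$ classes. If $\iii$ is close to $\ell$, then a block preceded by the prefix $\kkk$ is close to $\fii_\kkk^{-1}(\ell)$, a line parallel to $\theta_\kkk$.

Given $\kkk$, the sum of $r_\jjj^u$ over the reduced blocks $\jjj$ which are close to this line and do not fail is at most $(N+1)^m$. Indeed, there are at most that many possible ratios, and by the definition of the test each ratio contributes at most $1$. For a failing block we use the trivial bound $m^{n_h}$. Summing over the blocks from the last to the first, we get
\[
  \sum_{\iii\in\Gamma_L\text{ close to }\ell}r_\iii^u\le H2^{M^H}m^{M^H}(N+1)^{mM^H}m^{\eps'N}.
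\]
As $r_\iii^{\eps/4}\le\rmax^{\eps L/4}$, this gives \eqref{eq:wordlength} for large $L$.

The exceptional set for \eqref{eq:wordlength} has measure exponentially small in $L$. Discard these sets for all $L\ge\log\rho_0/\log\rmin$. Their union has measure at most $\rho_0^c$ for a suitable $c>0$. Let $\theta$ be one of the remaining directions and let $\rho\le\rho_0$. The words in $\Gamma(\rho)$ have at most $C\log(1/\rho)$ different lengths, all at least $\log\rho_0/\log\rmin$. The tube $T(x,\theta,\rho)$ is covered by $C$ parallel tubes of radius $\rmin\rho$, and a word of $\Gamma(\rho)$ whose cylinder meets one of these is close to its axis. By \eqref{eq:wordlength}, the left-hand side of \eqref{eq:tubes} is at most $C\log(1/\rho)\rho^{-(s-k+\eps/2)}$. This suffices when $\rho_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slices}]
Fix $\eps>0$. By Proposition~\ref{prop:tubes}, almost every $\theta$ satisfies \eqref{eq:tubes} for all $x$ and all small $\rho$. The sets $X_\iii$, $\iii\in\Gamma(\rho)$, cover $X$ and have diameter at most $\rho$. Hence $\udimb(X\cap\ell)\le s-k+\eps$ for every line $\ell$ parallel to $\theta$. Let $\eps\to0$ along a sequence.
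\end{proof}

\section{Visible parts}\label{sec:visible}

Fix $0<\eps<(s-k)/2$ and write
\[
  t=k+\eps,\qquad\alpha=s-\eps,
\]
so that $k<t<\alpha<d$. Frostman's lemma \cite[Theorem~8.8]{Mattila1995} provides a probability measure $\mu$ on $X$ with $\mu(B(x,R))\le CR^{s-\eps/2}$ for all $x$ and $R$. In particular, $I_\alpha(\mu)<\infty$ and $\mu(B(x,R))\le CR^t$. Let $\mu_\jjj=\fii_\jjj\mu$ be the pushforward of $\mu$ to $X_\jjj$.

To a scale $0<\rho<1$ we attach the much larger scale
\[
  \delta=\rho^{\eps/(2d+5)}.
\]
A pair $(x,\theta)\in X\times S^k$ is \emph{$\rho$-shadowed} if there is $\jjj\in\Gamma(\delta)$ such that
\begin{equation}\label{eq:shadow}
  \langle z-x,\theta\rangle>0\text{ for all }z\in X_\jjj\quad\text{and}\quad\mu_\jjj(T(x,\theta,6\rho))\ge\delta\rho^k.
\end{equation}
Thus $X_\jjj$ lies in front of $x$ and puts a fair amount of mass near the line of sight.

A shadowed point may still be visible. The following lemma shows that such points admit a cover of dimension close to $k$. This is the step in which the size of a projection is multiplied by the size of the largest slice.

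\begin{lemma}\label{lem:holes}
There is $c>0$ such that for all small $\rho$, and all $\theta$ outside a set of measure at most $\rho^c$, there is a family $\UU(\theta,\rho)\subset\Sigma_*$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item We have $r_\kkk\le6\rho$ for all $\kkk\in\UU(\theta,\rho)$, and $\sum_{\kkk\in\UU(\theta,\rho)}r_\kkk^{k+4\eps}\le1$.
\item If $\iii\in\Gamma$, $\pi\iii\in\Vis_\theta(X)$, and $(\pi\iii,\theta)$ is $\rho$-shadowed, then $\iii$ has a prefix in $\UU(\theta,\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We require that $\theta$ satisfy the conclusion of Proposition~\ref{prop:tubes} with $\rho_0=6\rho$, and that $E_\alpha(\mu,\theta_\jjj)\le\delta^{-1}$ for all $\jjj\in\Gamma(\delta)$. The words in $\Gamma(\delta)$ have length at most $C\log(1/\delta)$, so for small $\rho$ they have at most $\delta^{-1/2}$ distinct orthogonal parts. By \eqref{eq:energy} and Markov's inequality, the second requirement excludes a set of measure at most $C\delta^{1/2}$. The excluded directions therefore have total measure at most $\rho^c$ for some $c>0$.

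Fix $\jjj\in\Gamma(\delta)$. A change of variables gives $E_\alpha(\mu_\jjj,\theta)=r_\jjj^{-\alpha}E_\alpha(\mu,\theta_\jjj)\le C\delta^{-d-1}$. So $P_\theta\mu_\jjj$ has a density $f\in L^2(\theta^\perp)$. Since $0<\alpha-k<1$, we have $|e^{i\tau}-1|^2\le C|\tau|^{\alpha-k}$ for real $\tau$, and Plancherel's theorem yields
\begin{equation}\label{eq:modulus}
  \|f(\cdot+w)-f\|_2^2\le C\delta^{-d-1}|w|^{\alpha-k},\qquad w\in\theta^\perp.
\end{equation}
For $j\ge0$, let $\rho_j=6\rho2^{-j}$ and let $F_j(y)$ be the mean value of $f$ over the ball $B(y,\rho_j)$ of $\theta^\perp$.

Suppose that $x\in\Vis_\theta(X)$ satisfies \eqref{eq:shadow} with this $\jjj$, and put $y=P_\theta x$. Then $y\notin P_\theta X_\jjj$, because a point of $X_\jjj$ projecting to $y$ would hide $x$. As $P_\theta X_\jjj$ is compact, $F_j(y)=0$ for all large $j$. On the other hand, $F_0(y)\ge\delta/C$ by \eqref{eq:shadow}. By telescoping, there is a constant $c_0>0$, depending only on $d$ and $\eps$, such that $y$ belongs to one of the sets
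\[
  Y_{\jjj,j}=\{y\in\theta^\perp:F_j(y)-F_{j+1}(y)\ge c_0\delta2^{-j\eps/2}\},\qquad j\ge0.
\]

We estimate the size of these sets. By Jensen's inequality,
\[
  |F_j(y)-F_{j+1}(y)|^2\le C\rho_j^{-2k}\int_{B(y,\rho_j)}\int_{B(y,\rho_j)}|f(z)-f(z')|^2\dd z\dd z'.
\]
Sum this over a maximal $\rho_j$-separated subset $Y'$ of $Y_{\jjj,j}$. The balls have bounded overlap, so \eqref{eq:modulus} gives
\[
  \#Y'\,c_0^2\delta^22^{-j\eps}\le C\rho_j^{-2k}\int_{|w|\le2\rho_j}\|f(\cdot+w)-f\|_2^2\dd w\le C\delta^{-d-1}\rho_j^{\alpha-2k}.
\]
Since $2^{j\eps}\le\rho_j^{-\eps}$, the set $Y_{\jjj,j}$ is covered by at most $C\delta^{-d-3}\rho_j^{-(2k-s+2\eps)}$ balls of radius $\rho_j$.

Let $\UU_{\jjj,j}$ be the set of $\kkk\in\Gamma(\rho_j)$ for which $P_\theta X_\kkk$ meets $Y_{\jjj,j}$. Applying \eqref{eq:tubes} to the tube over each ball, we find that
\[
  \#\UU_{\jjj,j}\le C\delta^{-d-3}\rho_j^{-(2k-s+2\eps)}\rho_j^{-(s-k+\eps)}=C\delta^{-d-3}\rho_j^{-k-3\eps}.
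\]
Let $\UU(\theta,\rho)$ be the union of the families $\UU_{\jjj,j}$ over $\jjj\in\Gamma(\delta)$ and $j\ge0$. Property (2) holds because each $\iii\in\Gamma$ has a prefix in every $\Gamma(\rho_j)$. Finally, by Lemma~\ref{lem:count},
\[
  \sum_{\kkk\in\UU(\theta,\rho)}r_\kkk^{k+4\eps}\le C\delta^{-2d-4}\sum_{j\ge0}\rho_j^\eps\le C\delta^{-2d-4}\rho^\eps=C\delta,
\]
which proves (1) for small $\rho$.
\end{proof}

Next we show that shadows are the rule for any distribution of mass whose dimension exceeds $k$ at all scales. The distribution need not be related to $\mu$. Call $\iii\in\Gamma(\rho)$ \emph{$\theta$-exposed} if there are $x\in X_\iii$ and $\theta'\in S^k$ with $|\theta'-\theta|<2\rho$ such that $(x,\theta')$ is not $\rho$-shadowed. This is an open condition on $\theta$.

\begin{lemma}\label{lem:shadows}
There is $c>0$ such that the following holds for all small $\rho$. If $q\colon\Gamma(\rho)\to[0,\infty)$ satisfies $q[\jjj]\le r_\jjj^t$ for all $\jjj\in\Sigma_*$, then
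\[
  \int\sum_{\iii\text{ is $\theta$-exposed}}q(\iii)\dd\lambda(\theta)\le\rho^c.
\]
\end{lemma}

\begin{proof}
Put $\gamma=\eps/3$, $\eta=\gamma/(k+2)$, and $\kappa=\delta^{\eta/(4d+4)}$, so that $\rho<\delta<\kappa$. For $\kkk\in\Gamma(\kappa)$, define
\[
  \nu_\kkk=\sum_{\iii\in\Gamma(\rho),\ \kkk\preceq\iii}q(\iii)\mu_\iii,\qquad\nu'_\kkk=\sum_{\jjj\in\Gamma(\delta),\ \kkk\preceq\jjj}q[\jjj]\mu_\jjj.
\]
Both measures are supported on $X_\kkk$ and have mass $q[\kkk]$. Let $\nu=\sum_\kkk\nu_\kkk$ and $\nu'=\sum_\kkk\nu'_\kkk$. Their total mass is at most $1$.

\emph{Step 1: Energies.} We claim that
\begin{equation}\label{eq:frostman}
  \nu(B(x,R))\le CR^{k+2\gamma}\quad\text{and}\quad\nu'(B(x,R))\le CR^{k+2\gamma}
\end{equation}
for all $x$ and all $0<R<1$. Note that $t-\gamma=k+2\gamma$. If $R\ge\rho$, then by Lemma~\ref{lem:count} the ball meets at most $CR^{-\gamma}$ sets $X_\jjj$ with $\jjj\in\Gamma(R)$, and $q[\jjj]\le R^t$ for each of them. If $R<\rho$, then it meets at most $C\rho^{-\gamma}\le CR^{-\gamma}$ sets $X_\iii$ with $\iii\in\Gamma(\rho)$, and each contributes at most $r_\iii^t\cdot C(R/r_\iii)^t$. This proves the first bound. The second follows in the same way with $\delta$ in place of $\rho$. As $\diam(X_\kkk)\le\kappa$, we deduce from \eqref{eq:frostman} that
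\begin{equation}\label{eq:energies}
  \sum_\kkk\bigl(I_{k+\gamma}(\nu_\kkk)+I_{k+\gamma}(\nu'_\kkk)\bigr)\le C\quad\text{and}\quad\sum_\kkk I_k(\nu_\kkk)\le C\kappa^{2\gamma}.
\end{equation}

\emph{Step 2: Comparison of densities.} For almost every $\theta$, each $P_\theta\nu_\kkk$ has a density $f_\kkk\in L^2(\theta^\perp)$, which we take to vanish off $P_\theta X_\kkk$. Let $\bar f_\kkk(y)$ be $P_\theta\nu'_\kkk(B(y,\rho))$ divided by the $k$-dimensional volume of $B(y,\rho)$. Write
\[
  G(\theta)=\sum_\kkk\|f_\kkk\|_2^2,\qquad D(\theta)=\sum_\kkk\|f_\kkk-\bar f_\kkk\|_2^2.
\]
By \eqref{eq:energy} and \eqref{eq:energies}, $\int G\dd\lambda\le C\kappa^{2\gamma}$.

The Fourier transform of $\bar f_\kkk$ is $\widehat{\nu'_\kkk}(\xi)\chi(\rho\xi)$, where $|\chi|\le1$ and $|1-\chi(\xi)|\le C|\xi|$. The measure $\nu'_\kkk$ is obtained from $\nu_\kkk$ by redistributing mass within sets $X_\jjj$ of diameter at most $\delta$. Hence the Fourier transform of $f_\kkk-\bar f_\kkk$ is bounded by $C\delta|\xi|q[\kkk]$. Use this bound for $|\xi|\le\delta^{-1/(k+2)}$. At the remaining frequencies we have $1\le\delta^\eta|\xi|^\gamma$. It follows that
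\[
  D(\theta)\le C\delta+2\delta^\eta\sum_\kkk\bigl(E_{k+\gamma}(\nu_\kkk,\theta)+E_{k+\gamma}(\nu'_\kkk,\theta)\bigr),
\]
and so $\int D\dd\lambda\le C\delta^\eta$ by \eqref{eq:energy} and \eqref{eq:energies}.

\emph{Step 3: Discarding the front.} Fix $\theta$ as in Step 2. For $y\in\theta^\perp$, let
\[
  V(y)=\{\kkk\in\Gamma(\kappa):y\in P_\theta X_\kkk\text{ and }\bar f_\kkk(y)\ge\delta^{1/2}\}.
\]
Write $a_\kkk=\min_{z\in X_\kkk}\langle z,\theta\rangle$. Let $W(y)$ consist of those $\kkk\in V(y)$ with $a_\kkk\ge\max_{\kkk'\in V(y)}a_{\kkk'}-2\kappa$. All the sets $X_\kkk$ with $\kkk\in W(y)$ meet a single segment of length $3\kappa$ on the line $P_\theta^{-1}(y)$. Thus $\#W(y)\le C\kappa^{-\gamma/2}$ by Lemma~\ref{lem:count}.

Call $x\in X_\kkk$ \emph{deep} for $\kkk$ if $\kkk\in V(P_\theta x)\setminus W(P_\theta x)$. Let $U(\theta)$ be the sum over $\kkk$ of the $\nu_\kkk$-measure of the points which are not deep for $\kkk$. If $y\in P_\theta X_\kkk$ and $\kkk\notin V(y)$, then $f_\kkk(y)\le\delta^{1/2}+|f_\kkk(y)-\bar f_\kkk(y)|$. The set $P_\theta X$ has bounded volume, so the Cauchy--Schwarz inequality gives
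\begin{align*}
  U(\theta)&\le\sum_\kkk\int_{P_\theta X}\bigl(\delta^{1/2}+|f_\kkk-\bar f_\kkk|\bigr)\dd y+C\kappa^{-\gamma/2}\int_{P_\theta X}\max_\kkk f_\kkk\dd y\\
  &\le C\,\#\Gamma(\kappa)\bigl(\delta^{1/2}+D(\theta)^{1/2}\bigr)+C\kappa^{-\gamma/2}G(\theta)^{1/2}.
\end{align*}
Here $\#\Gamma(\kappa)\le C\kappa^{-d-1}=C\delta^{-\eta/4}$. By Step 2, the last line has $\lambda$-integral at most $C\delta^{\eta/4}+C\kappa^{\gamma/2}$. This is at most $\rho^c$ for a suitable $c>0$ and all small $\rho$.

\emph{Step 4: Deep points are shadowed.} Let $\iii\in\Gamma(\rho)$ have the prefix $\kkk\in\Gamma(\kappa)$, and suppose that some $x\in X_\iii$ is deep for $\kkk$. We show that $\iii$ is not $\theta$-exposed. It then follows that the sum of $q(\iii)$ over the exposed words is at most $U(\theta)$, which completes the proof.

Since $x$ is deep, there is $\kkk'\in V(P_\theta x)$ with $a_{\kkk'}>a_\kkk+2\kappa$. Therefore $\langle z-x,\theta\rangle>\kappa$ for all $z\in X_{\kkk'}$. Moreover, $\nu'_{\kkk'}(T(x,\theta,\rho))\ge\delta^{1/2}\rho^k/C\ge\delta\rho^k$ for small $\rho$. The coefficients $q[\jjj]$ in the definition of $\nu'_{\kkk'}$ sum to at most $1$. Hence some $\jjj\in\Gamma(\delta)$ with $\kkk'\preceq\jjj$ satisfies $\mu_\jjj(T(x,\theta,\rho))\ge\delta\rho^k$.

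Let $x'\in X_\iii$ and $|\theta'-\theta|<2\rho$. By \eqref{eq:transversal} and $\diam(X)=1$, we have $X\cap T(x,\theta,\rho)\subset T(x',\theta',6\rho)$. We also have $\langle z-x',\theta'\rangle>\kappa-3\rho>0$ for all $z\in X_\jjj$ when $\rho$ is small. So $(x',\theta')$ satisfies \eqref{eq:shadow}.
\end{proof}

We now phrase Lemma~\ref{lem:shadows} as a test. Let $Q\in\PP_n$ and $\iii\in\Sigma_n$. An integer $0\le a\le(1-\eps)n$ is a \emph{spreading time} of $\iii$ for $Q$ if
\begin{equation}\label{eq:spread}
  \frac{Q[\iii|_b]}{Q[\iii|_a]}\le\Bigl(\frac{r_{\iii|_b}}{r_{\iii|_a}}\Bigr)^t\quad\text{for all }a\le b\le n.
\end{equation}
These are analogues of the Pliss times used in hyperbolic dynamics. Put $\rho(n)=\rmax^{\eps n}$. Let $\mathcal B(Q,\theta)$ be the set of $\iii\in\Gamma_n$ for which there are a spreading time $a$ and a point $x\in X_{\sigma^a\iii}$ such that $(x,\theta_{\iii|_a})$ is not $\rho(n)$-shadowed.

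\begin{lemma}\label{lem:test}
This test is rare.
\end{lemma}

\begin{proof}
Fix $Q\in\PP_n$, an integer $0\le a\le(1-\eps)n$, and $\jjj\in\Sigma_a$. For $\kkk\in\Gamma(\rho(n))$, let $q_\jjj(\kkk)$ be the sum of $Q(\iii)/Q[\jjj]$ over those $\iii\in\Gamma_n$ which begin with $\jjj\kkk$ and have $a$ as a spreading time. If $q_\jjj[\kkk']>0$ for a word $\kkk'$, then one such $\iii$ begins with $\jjj\kkk'$, and \eqref{eq:spread} gives
\[
  q_\jjj[\kkk']\le Q[\jjj\kkk']/Q[\jjj]\le r_{\kkk'}^t.
\]
So Lemma~\ref{lem:shadows} applies to $q_\jjj$.

Suppose that $\iii\in\mathcal B_2(Q,\theta)$ on account of the spreading time $a$. The word $\sigma^a\iii$ is reduced and has length at least $\eps n$, so it has a prefix $\kkk\in\Gamma(\rho(n))$. As $\rmin^n\le\rho(n)$, this prefix is $\theta_{\iii|_a}$-exposed. Consequently,
\[
  Q(\mathcal B_2(Q,\theta))\le\sum_{a\le(1-\eps)n}\ \sum_{\jjj\in\Sigma_a}Q[\jjj]\sum_{\kkk\text{ is $\theta_\jjj$-exposed}}q_\jjj(\kkk).
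\]
By Lemma~\ref{lem:shadows} and the rotation invariance of $\lambda$, the integral of the right-hand side is at most $(n+1)\rho(n)^c$ for large $n$.
\end{proof}

It remains to cut the coding of a visible point into pieces. Apart from a small proportion of letters, each piece is either likely for $Q_h$ or supplied by Lemma~\ref{lem:holes}.

\begin{proof}[Proof of Theorem~\ref{thm:visible}]
By compactness, $P_\theta(\Vis_\theta(X))=P_\theta X$. The lower bound thus follows from the Marstrand--Mattila theorem. If $s\le k$, the upper bound is trivial. So assume that $s>k$ and keep the notation of this section.

Apply Proposition~\ref{prop:decrement} to $\eps$ and the test of Lemma~\ref{lem:test}. Let $\Theta_n'$ be the set of $\theta$ for which, for some $h<H$ and some word $\jjj$ with $|\jjj|\le N$, the direction $\theta_\jjj$ is exceptional in Lemma~\ref{lem:holes} at the scale $\rho(n_h)$. Then $\lambda(\Theta_n')\le Hg(N)\rho(n)^c$, which decays exponentially in $n$. By the Borel--Cantelli lemma, almost every $\theta$ lies outside $\Theta_n\cup\Theta_n'$ for all large $n$. Fix such a direction and a large $n$.

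Let $\iii\in\Gamma$ be such that $\pi\iii\in\Vis_\theta(X)$, and let $h$ be the index which Proposition~\ref{prop:decrement} provides for $\iii|_N$. We read $\iii$ from left to right and cut it into pieces, stopping as soon as at least $N$ letters have been read. Suppose that $p<N$ letters have been read. Let $\jjj$ be the $n_h$-block containing the next letter, and let $a\in\{0,\ldots,n_h-1\}$ be the number of letters of $\jjj$ already read. The next piece is chosen as follows.
\begin{enumerate}[(I)]
\item If the block $\jjj$ fails for $(Q_h,\theta)$, or if $a>(1-\eps)n_h$, the piece is the remainder of the block.
\item If (I) does not apply and $a$ is not a spreading time of $\jjj$ for $Q_h$, let $b\le n_h$ be the largest integer violating \eqref{eq:spread}. The piece is $\sigma^a(\jjj|_b)$, which is non-empty.
\item Otherwise, $a$ is a spreading time of a reduced block which does not fail. Since $\pi\sigma^p\iii\in X_{\sigma^a\jjj}$, the pair $(\pi\sigma^p\iii,\theta_{\iii|_p})$ is $\rho(n_h)$-shadowed. By \eqref{eq:magnify}, the point $\pi\sigma^p\iii$ is also visible from the direction $\theta_{\iii|_p}$. Lemma~\ref{lem:holes} gives a prefix of $\sigma^p\iii$ in $\UU(\theta_{\iii|_p},\rho(n_h))$, and we take it as the piece.
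\end{enumerate}
A piece of type (III) may run past the end of the block, and past the $N$th letter. Let $\mathcal W_n$ be the set of all words obtained in this way by concatenating the pieces. The sets $X_\kkk$, $\kkk\in\mathcal W_n$, cover $\Vis_\theta(X)$, and $|\kkk|\ge N$ for all $\kkk\in\mathcal W_n$.

The number of pieces is bounded by a constant $J$ independent of $n$. Indeed, a piece of type (III) has ratio at most $6\rmax^{\eps n}$, hence length at least $n/C$, and $N=M^Hn$. At most $M^H$ pieces end at the end of one of the blocks of $\iii|_N$, and these include all the pieces of type (I). A piece of type (II) which ends inside a block is followed by a piece of another type. Otherwise, multiplying the two inequalities which define the pieces would contradict the maximality of $b$. Note also that the pieces of type (I) have total length at most $2\eps N$.

Call the index $h$, together with the starting positions and the types of the pieces, the \emph{pattern} of $\iii$. There are at most $CN^J$ patterns. The pattern determines the length of each piece of type (I) or (II), because a last piece of either type ends with the $N$th letter. Fix a pattern and all the letters preceding one of its pieces. We bound the sum of $r_\kkk^{k+4\eps}$ over the possible values $\kkk$ of that piece.

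For type (I) and length $l$, the sum is at most $m^l$. For type (II), let $\jjj'$ be the part of the current block which has already been read. Then
\[
  r_\kkk^{k+4\eps}\le r_\kkk^t<Q_h[\jjj'\kkk]/Q_h[\jjj'],
\]
and the possible words $\kkk$ have equal length, so the sum is at most $1$. For type (III), the sum is at most $1$ by Lemma~\ref{lem:holes}. Summing over the pieces from the last to the first, and then over the patterns, we obtain
\[
  \sum_{\kkk\in\mathcal W_n}r_\kkk^{k+4\eps}\le CN^Jm^{2\eps N}.
\]

Let $\beta=k+4\eps+3\eps\log m/\log(1/\rmax)$. As $r_\kkk\le\rmax^N$ for $\kkk\in\mathcal W_n$, we conclude that
\[
  \sum_{\kkk\in\mathcal W_n}\diam(X_\kkk)^\beta\le CN^Jm^{-\eps N},
\]
which tends to zero as $n\to\infty$. Hence $\dimh(\Vis_\theta(X))\le\beta$ for almost every $\theta$. Letting $\eps\to0$ along a sequence gives $\dimh(\Vis_\theta(X))\le k$ for almost every $\theta$.
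\end{proof}

\end{document}
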